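\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\bG}{\mathbf G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\oX}{\overline X}
\newcommand{\oC}{\overline C}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\im}{Im}

\title[Exceptional modular varieties]{Exceptional modular varieties:\\ general type and canonical models}
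\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every noncompact quotient of an exceptional bounded symmetric
domain by a lattice is of general type.  The lattice may have torsion, and no
level structure is imposed.  For the $27$-dimensional tube domain of the Albert
algebra, and in particular for Baily's group $E_7(\Z)$, the perfect cone
compactification is the canonical model.  This follows from a bound $4\pi$ for
the slope of the ample cone, valid for all lattices.  For the $16$-dimensional
domain the canonical slope $12$ is below this bound.  There a mean value formula
on the minimal nilpotent orbit and a packing inequality show that the cusps
obstruct less than half of the modular forms.  Consequently no exceptional modular
variety is dominated by a unirational parameter space.
\end{abstract}

\maketitle

\section{Introduction}

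Our purpose is to determine the Kodaira dimension of the modular varieties of
exceptional type.  The basic example is the quotient of the tube domain over the
positive cone of the Albert algebra by Baily's group $E_7(\Z)$ \cite{Bai}.  It
carries Kim's modular form of weight $4$ \cite{Kim} and Gross's variation of Hodge
structure of Calabi--Yau type \cite{Gro}.  The two definite integral Albert algebras
$J_I$ and $J_E$ define modular curves in it, and the scalar theta series of
Elkies--Gross \cite{EG} and H\"ohn \cite{Hoe} are the restrictions of Kim's form
to these curves.  Here we study the ambient variety, together with the quotients of
both exceptional domains by all other non-uniform lattices.

The classical counterpart is the moduli space $A_g$ of principally polarized abelian
varieties.  Tai, Freitag, and Mumford proved that it is of general type for $g\ge7$
\cite{Tai,Fre,Mum2}, and Shepherd-Barron identified its canonical model with the
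perfect cone compactification for $g\ge12$ \cite{SB}.  Orthogonal modular
varieties are treated by Gritsenko--Hulek--Sankaran and Ma \cite{GHS,Ma}.  Recent
work of Horinaga--Maeda covers unitary Shimura varieties and arbitrary arithmetic
subgroups for several series of classical tube domains \cite{HM1,HM2}.

For the exceptional domains, the general theorems of Tai and Mumford give general
type after passage to a sufficiently small subgroup \cite[Chapter~IV]{AMRT},
\cite{Mum1}.  To our knowledge the Kodaira dimension was unknown even for Baily's
group.  The usual constructions of forms of small slope are missing there: one has no
theta constants, and the cusp forms of Kim--Yamauchi \cite{KY} begin in weight
$20$, above the canonical weight $18$.

Our proof constructs no individual modular form.  Its first ingredient goes back to
Bakker--Tsimerman, who obtain positivity from disjoint horoballs for ball quotients
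and Hilbert modular varieties \cite{BT1,BT2}.  In higher rational rank horoballs
necessarily overlap.  We show that sufficiently deep ones overlap only if their
unipotent elements commute, and we cut them off simultaneously, in the manner of a
symplectic cut \cite{Ler}, by Kiselman's minimum principle \cite{Kis}.  The second
ingredient is Tai's count of Fourier--Jacobi obstructions \cite{Tai}.  We interpret
it as the mean number of cusps close to a random point, which can be bounded
without knowing the lattice.

Throughout, $D_0$ is one of the two exceptional domains:
\[
\begin{array}{c|c|c|c}
 \text{type}&\text{dimension}&\text{rank}&\text{canonical weight }h\\\hline
 E_6&16&2&12\\
 E_7&27&3&18
\end{array}
\]
Put $D=D_0^d$ and $G=\Aut(D_0)^d$, where $d\ge1$.  An \emph{exceptional modular
variety} is a quotient $X=\Gamma\backslash D$ by an irreducible lattice
$\Gamma\subset G$ which is not cocompact.  This includes every noncompact
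connected Shimura variety whose adjoint group is $\Q$-simple of type $E_6$ or $E_7$.
General type refers to a smooth projective model of $X$.  We write $\oX$ for the
perfect cone compactification, $\Delta$ for its reduced boundary, and $L$ for the
$\Q$-divisor class of modular forms of weight $1$.

Section~\ref{sec:cusps} sets up the cusps and their unipotent elements, and
Section~\ref{sec:sing} treats the singularities.  The slope bound is proved in
Section~\ref{sec:slope} and the mean value estimates in Section~\ref{sec:mass}.
Section~\ref{sec:albert} returns to the two Albert algebras.

\begin{theorem}[general type]\label{thm:main}
Every exceptional modular variety is of general type.  More precisely, $\oX$ has
canonical singularities, $K_{\oX}=hL-\Delta$, and the following hold.
\begin{enumerate}
\item If $D_0$ has type $E_7$, or if $d\ge2$, then $K_{\oX}$ is ample.  Thus $\oX$
is the canonical model of $X$.
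\item If $D_0$ has type $E_6$ and $d=1$, then
$\vol(K_{\oX})>\frac12(12L)^{16}$.
\end{enumerate}
\end{theorem}

Part (1) follows from the next statement, since $4\pi<18$ and $4\pi/\sqrt2<12$.

\begin{theorem}[uniform slope bound]\label{thm:slope}
For every exceptional modular variety, $aL-\Delta$ is ample on $\oX$ if
$a>4\pi/\sqrt d$.  For Baily's group it is not ample if $a\le12$.
\end{theorem}

Gross asks whether the variation of Hodge structure on the $27$-dimensional domain
comes from algebraic geometry \cite{Gro}.  Theorem~\ref{thm:main} restricts the base
of any family whose period map dominates an exceptional modular variety.  For
example, the base cannot be an open subset of a space of hypersurfaces or complete
intersections in a projective space.

\begin{corollary}[parameter spaces]\label{cor:base}
No unirational or rationally connected variety dominates an exceptional modular
variety $X$.  Every variety with a dominant generically finite rational map to $X$
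is of general type.
\end{corollary}

Cocompact lattices are not treated here.  Their torsion elements can give
noncanonical singularities, which require a different argument.

\section{Cusps, unipotent elements, and perfect cones}\label{sec:cusps}

\subsection{Siegel coordinates and the moment map}

By Margulis's arithmeticity theorem \cite{Mar}, there is an absolutely simple
adjoint group over a totally real field $\Bbbk$ whose restriction of scalars $\bG$
satisfies $G=\bG(\R)^0$, and $\Gamma\subset\bG(\Q)$ is arithmetic.  There are no
compact factors, since $\Gamma$ is not cocompact.  Hence $[\Bbbk:\Q]=d$.

We use the following standard facts from \cite[Chapter~III]{AMRT} and \cite{Sat,FK}.
For a proper boundary component $F$ of $D$, let $U(F)\subset\fg$ be the centre of
the nilradical of the corresponding parabolic subalgebra.  It is a Euclidean Jordan
algebra, with open positive cone $C(F)$.  The nonzero faces of the closure $\oC(F)$
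are again cones $\oC(F')$.  The stabilizer of $F$ is the Jacobson--Morozov parabolic
of any $v\in C(F)$.  Hence $F$ is rational if $C(F)$ contains a rational vector.
We call rational boundary components \emph{cusps}.

There are coordinates $z=(u,\xi,b)\in U(F)_\C\times\C^m\times F$ in which
\[
 D=\{z:Y_F(z)\in C(F)\},\qquad Y_F(z)=\im u-Q_b(\xi),
\]
with $Q_b$ real quadratic.  For $v\in U(F)_\C$ the element $\exp v$ translates $u$
by $v$, and we write $z+v$ for $\exp(v)z$.  Let $\varpi_F$ be the frame of $L$ with
$\varpi_F^h=du\wedge d\xi\wedge db$.  For the invariant metric,
\[
 \Phi_F:=-\log\|\varpi_F\|^2=-\log\det Y_F+\varphi(b),\qquad
 \omega:=dd^c\Phi_F=c_1(L),
\]
where $dd^c=\frac i{2\pi}\partial\bar\partial$.

A maximal $\R$-split torus determines commuting long root subalgebras
$\mathfrak{sl}_2(\R)$, indexed by $1\le j\le r$, where $r$ is the rank of $D$.  In
the $j$-th one put
\[
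 e_j^{+}=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
 e_j^{-}=\begin{pmatrix}0&0\\-1&0\end{pmatrix},\qquad
 \eta_j=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
The boundary components $F_{\mathbf s}$ fixed by the torus are indexed by the
nonzero $\mathbf s\in\{0,\pm1\}^r$.  The element $\eta_{\mathbf s}=\sum s_j\eta_j$
has eigenvalues in $[-2,2]$ on $\fg$, its $2$-eigenspace is $U(F_{\mathbf s})$, and
the $e_j^{s_j}$ with $s_j\ne0$ form a Jordan frame there.  Any two boundary
components are fixed by a common maximal split torus.

Let $(\ ,\ )$ be the Killing form multiplied by $-1/(2h)$, so that
$(e_j^+,e_j^-)=1$.  In the Cartan decomposition
$\fg=\mathfrak k_z\oplus\mathfrak p_z$ at $z\in D$ it is positive on $\mathfrak k_z$
and negative on $\mathfrak p_z$.  Reversing the second sign gives a norm
$\|\ \|_z$.  Let $H_z$ be the central element of $\mathfrak k_z$ which defines the
complex structure, and put
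\[
 \mu_v(z)=\frac{(v,H_z)}{2\pi}.
\]
This is the moment map of $\omega$.  For $v\in U(F)$,
\begin{equation}\label{eq:moment}
 4\pi\mu_v(z)=\Tr\bigl(v\circ Y_F(z)^{-1}\bigr)
 =\frac{d}{d\tau}\Big|_{\tau=0}\Phi_F(z-i\tau v).
\end{equation}
Indeed, by equivariance under the stabilizer of $F$ it suffices to check this at the
base point, where $(e_j^\pm,H_z)=1/2$.  Inversion reverses the order of a symmetric
cone, so
\begin{equation}\label{eq:monotone}
 0\le\mu_v(z+ix)\le\mu_v(z)\qquad\bigl(v,x\in\oC(F)\bigr).
\end{equation}

\begin{lemma}\label{lem:norm}
Let $v$ and $w$ be finite sums of elements of cones $\oC(F)$, with $F$ allowed to
vary.  For every $z\in D$,
\[
 \|v\|_z\le4\pi\mu_v(z),\qquad
 |(v,w)|\le16\pi^2\mu_v(z)\mu_w(z),\qquad
 (v,v)\le8\pi^2\mu_v(z)^2.
\]
\end{lemma}

\begin{proof}
By the spectral theorem, $v$ is a sum of conjugates of vectors $e_j^+$.  The
stabilizer of $z$ is transitive on the conjugates of the ray $\R_{>0}e_j^+$.  For
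one summand $e$ we may therefore compute in $\mathfrak{sl}_2(\R)$ at the point $i$.
There $\|e\|_z=4\pi\mu_e(z)$, and the $\mathfrak k_z$-component of $e$ has norm
$\|e\|_z/\sqrt2$.  The triangle inequality gives the first assertion, and
Cauchy--Schwarz the second.  For the third, bound $(v,v)$ by the squared norm of the
$\mathfrak k_z$-component of $v$.
\end{proof}

\subsection{A Shimizu lemma}

For a cusp $F$ put $\Lambda_F=\{v\in U(F):\exp v\in\Gamma\}$, and let
\[
 \cS=\bigcup_F\bigl(\Lambda_F\cap C(F)\bigr).
\]
Thus $\cS\cap\oC(F)$ consists of all nonzero points of $\Lambda_F$ in $\oC(F)$.

\begin{lemma}[integrality and orthogonality]\label{lem:shimizu}
For $v,w\in\cS$, either $(v,w)=0$ or $(v,w)\ge d$.  Every set of pairwise orthogonal
elements of $\cS$ lies in $\oC(F)$ for some cusp $F$.
\end{lemma}

\begin{proof}
Choose a torus with $v\in C(F_{\mathbf s})$ and $w\in C(F_{\mathbf s'})$, and put
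$A=\{j:s_j=-s_j'\ne0\}$.  Conjugate by
$\exp(-\tau(\eta_{\mathbf s}+\eta_{\mathbf s'}))$ and let $\tau\to\infty$.  Then $v$
and $w$ tend to their Peirce projections $v_0$ and $w_0$ for the idempotents
$\sum_{j\in A}e_j^{s_j}$ and $\sum_{j\in A}e_j^{-s_j}$.  These are positive definite
elements of two opposite Jordan algebras.  By homogeneity of the cone and the
spectral theorem, a further conjugation in the common Levi subgroup gives
\[
 v_0=\sum_{j\in A}e_j^{s_j},\qquad
 w_0=\sum_{j\in A}\lambda_je_j^{-s_j},\qquad\lambda_j>0.
\]
The characteristic polynomial of $\Ad(\exp v\exp w)$ is unchanged in this process.
So is the contribution of each simple factor to $(v,w)$.  In particular,
$(v,w)=\sum_{j\in A}\lambda_j$.

The $j$-th $\mathrm{SL}_2$-component of $\exp v_0\exp w_0$ has trace $2-\lambda_j$.
The squares of its eigenvalues are eigenvalues of $\Ad(\exp v\exp w)$, which
preserves a lattice.  Hence every $\lambda_j$ is an algebraic integer.  The
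contributions of the $d$ simple factors to $(v,w)$ are the conjugates of one element
of $\Bbbk$, namely the value of the $\Bbbk$-bilinear form.  They are nonnegative
algebraic integers.  Either they all vanish, or their product is at least $1$ and
their sum is at least $d$.

If $(v,w)=0$, then $A$ is empty, so $\mathbf s$ and $\mathbf s'$ extend to a common
sign vector.  Thus $v$ and $w$ lie in a common closed cone.  They then lie in the
face $\oC(F')$ for which $v+w\in C(F')$.  This $F'$ is rational, and $v+w\in\cS$.
Given a pairwise orthogonal set, choose a finite sum $v\in C(F)$ of its elements with
$\dim U(F)$ maximal.  For any element $w$ of the set, the preceding construction
gives $F'=F$, and hence $w\in\oC(F)$.
\end{proof}

\subsection{The perfect cone compactification}\label{subsec:perfect}

The cones over the faces of the convex hulls of the sets $\cS\cap\oC(F)$ form a
$\Gamma$-admissible fan \cite[Chapter~II, \S5]{AMRT}.  Its toroidal compactification
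is $\oX$.  Let $f$ be the function which is linear on each cone and equals $1$ at
the vertices of the convex hull.  These vertices are the primitive generators of the
rays.  On a maximal cone in $\oC(F)$, the function $f$ agrees with a linear form
which is at least $1$ on $\cS\cap\oC(F)$.  In particular, $f\ge1$ on $\cS$.

Fix a neat normal subgroup $\Gamma'\subset\Gamma$ of finite index.  Let $X'$ be a
smooth projective toroidal compactification of $\Gamma'\backslash D$ whose fan refines
this one, and put
\[
 \Delta'=\sum_\rho f(\rho)D_\rho.
\]
Here $D_\rho$ runs over the boundary divisors of $X'$, and $\rho$ is the ray generator
which is primitive for $\Gamma'$.

\section{Elements of finite order and canonical singularities}\label{sec:sing}

If a linear map of finite order has eigenvalues $e^{2\pi i\theta_j}$ with
$0\le\theta_j<1$, its \emph{age} is $\sum_j\theta_j$.  We use the Reid--Tai criterion
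in the following form \cite{Tai}.  Suppose that a finite group acts on a manifold and
that every nontrivial element has age at least $1$ at each of its fixed points.  Then
the action is free in codimension one and the quotient has canonical singularities.

\begin{lemma}[the age bound]\label{lem:age}
Let $g\ne1$ be an element of finite order in $G\cap\bG(\Q)$ which fixes $z\in D$.
Its age on $T_zD$ is at least $1$.
\end{lemma}

\begin{proof}
Put $g$ in a maximal torus of the stabilizer of $z$.  Its eigenvalues on $T_zD$ are
$\alpha(g)=e^{2\pi i\theta_\alpha}$, where $\alpha$ runs over the positive noncompact
roots.  Suppose that $\sum_\alpha\theta_\alpha<1$, and fix $\alpha$.

Normalize the roots to have norm $2$.  Exactly $h-2$ positive noncompact roots $\beta$
have inner product $1$ with $\alpha$.  Their orthogonality graph is regular: it is
the Petersen graph for $E_6$, and the Clebsch graph of valency $5$ for $E_7$.  For an
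edge $\{\beta,\beta'\}$, the vector $\gamma=\beta+\beta'-\alpha$ has norm $2$.  It is
therefore a positive noncompact root, and it differs from $\alpha$.  The numbers
$\theta_\beta+\theta_{\beta'}$ and $\theta_\alpha+\theta_\gamma$ are congruent modulo
$1$ and lie in $[0,1)$, so they are equal.  Hence
$\theta_\beta+\theta_{\beta'}\ge\theta_\alpha$.  Averaging over the edges gives
\[
 1>\theta_\alpha+\sum_\beta\theta_\beta\ge\frac h2\,\theta_\alpha\ge6\theta_\alpha.
\]

Every compact root is a difference of two positive noncompact roots.  Thus all
eigenvalues $\zeta$ of $\Ad g$ have argument in $(-\pi/3,\pi/3)$, and $|\zeta-1|<1$.
They form a Galois-stable set of algebraic integers, because $g$ is rational.  Taking
norms gives $\zeta=1$.  Since $\bG$ is adjoint, $g=1$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:canonical}
The variety $\oX$ has canonical singularities, and $K_{\oX}=hL-\Delta$.  The divisor
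$\Delta$ is $\Q$-Cartier and pulls back to $\Delta'$.  For large $a$, the class
$aL-\Delta$ is ample.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:age} settles the interior.  Near a point over a cusp $F$, the variety
$\oX$ has the form $V/H$.  Here $V$ is open in a bundle of toric varieties over
$\C^m\times F$ with cocharacter lattice $\Lambda_F$, and $H$ is a finite subgroup of
$\Gamma_F/\exp\Lambda_F$, where $\Gamma_F$ is the stabilizer of $F$.  The boundary of
$V$ is $\Q$-Cartier with support function $f$.  The divisor of a primitive
$\rho\in\cS$ has discrepancy $f(\rho)-1\ge0$, so $V$ is canonical.  Choose an
$H$-equivariant toric resolution $\widetilde V\to V$.

Let $\gamma\in\Gamma_F$ represent a nontrivial element of $H$ which fixes a point of
$\widetilde V$ over $(\xi,b)$.  Write $\gamma^N=\exp v$ with $v\in\Lambda_F$.  Then
$\gamma$ centralizes $v$, and $g=\gamma\exp(-v/N)$ is a nontrivial rational element
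of finite order.  It acts affinely on the convex fibre of $D$ over $(\xi,b)$, so it
fixes a point $z$ there.  The elements $g$ and $\gamma$ have the same action on the
base $\C^m\times F$ and the same linear action on $U(F)$.

Let $\sigma$ be the regular cone of the stratum containing the fixed point of $\gamma$.
The tangent space there has a filtration whose pieces are the tangent space of the
base, $U(F)_\C/\C\sigma$, and the normal space of the stratum.  On the first two,
$\gamma$ acts as $g$ does.  On the last it acts by a monomial matrix, and the
underlying permutation is the action of $g$ on the rays of $\sigma$.  A monomial
$l$-cycle has eigenvalues $e^{2\pi i(\theta+j)/l}$, $0\le j<l$, for some
$\theta\in[0,1)$.  Its age is at least $(l-1)/2$, the age of the permutation.  Hence
the age of $\gamma$ is at least that of $g$ on $T_zD$, and so at least $1$.

Therefore $\widetilde V/H$ is canonical, and $H$ acts freely in codimension one on
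$\widetilde V$ and on $V$.  The discrepancies of $\widetilde V/H\to V/H$ are then those
of $\widetilde V\to V$, so $V/H$ is canonical.  Freeness in codimension one also gives
the assertions about $\Delta$.  It gives $K_{\oX}+\Delta=hL$ as well, since
$\varpi_F^h$ generates the log canonical sheaf of $V$.

Finally, a multiple of $f$ is a polarization function for the fan.  By Tai's
projectivity theorem \cite[Chapter~IV, \S2]{AMRT}, applied to $\Gamma'$ with the
unrefined fan, $-\Delta$ is relatively ample over the Baily--Borel compactification.
On the latter $L$ is ample.
\end{proof}

\section{The uniform slope bound}\label{sec:slope}

\subsection{Cutting off commuting horoballs}

Fix a rational number $t$ with $0<t<\sqrt d/(4\pi)$, and put
\[
 S(z)=\{v\in\cS:\mu_v(z)\le t\}.
\]
By Lemma~\ref{lem:norm} and discreteness of $\Gamma$, only finitely many $v$ occur as
$z$ varies in a compact set.  Hence $S(z)\subset S(z_0)$ for $z$ near $z_0$.  Since
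$16\pi^2t^2<d$, Lemmas~\ref{lem:norm} and~\ref{lem:shimizu} show that $S(z)$ is
pairwise orthogonal.

Let $S\subset\cS$ be any finite pairwise orthogonal set, and choose a cusp $F$ with
$S\subset\oC(F)$.  For $\lambda\in\R_{\ge0}^S$ write $x_\lambda=\sum_v\lambda_vv$ and
$|\lambda|=\sum_v\lambda_v$.  Define
\begin{equation}\label{eq:cut}
 \psi_S(z)=\inf\bigl\{\Phi_F(z-ix_\lambda)-\Phi_F(z)-4\pi t|\lambda|
 \ :\ z-ix_\lambda\in D\bigr\}.
\end{equation}
By \eqref{eq:moment},
\[
 \Phi_F(z-ix)-\Phi_F(z)=4\pi\int_0^1\mu_x\bigl(\exp(-i\tau x)z\bigr)\,d\tau\ge0.
\]
Thus $\psi_S$ is independent of $F$, its formation is $\Gamma$-equivariant, and
\begin{equation}\label{eq:lower}
 0\ge\psi_S(z)\ge-4\pi t\,\sup\{|\lambda|:Y_F(z)-x_\lambda\in C(F)\}.
\end{equation}
In particular, $\psi_S$ is locally bounded.  On the upper half-plane with $S=\{e^+\}$,
adding $\psi_S$ replaces the potential $-\log y$ by its tangent line above
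$y=1/(4\pi t)$.  This is the modification described in \cite[Section~3]{BT1}.

\begin{lemma}[the invariant potential]\label{lem:potential}
The function $\psi(z)=\psi_{S(z)}(z)$ is $\Gamma$-invariant and locally bounded, and
$\omega+dd^c\psi\ge0$.  Moreover, $\psi\le\psi_S$ for every $S$ as above.
\end{lemma}

\begin{proof}
The derivative of the expression in \eqref{eq:cut} with respect to $\lambda_v$ is
$4\pi(\mu_v(z-ix_\lambda)-t)$.  By \eqref{eq:monotone} it is positive if
$v\notin S(z)$, so such $v$ may be omitted.  Therefore
\[
 \psi_S(z)=\psi_{S\cap S(z)}(z)\ge\psi(z),
\]
with equality if $S\supset S(z)$.  In particular, $\psi=\psi_{S(z_0)}$ near $z_0$.

It remains to show that $\Phi_F+\psi_S$ is plurisubharmonic.  Kiselman's minimum
principle \cite{Kis} concerns a pseudoconvex open subset of $\C^n\times\C^l$ which is
invariant under real translations in $\C^l$ and has connected fibres over $\C^n$.  It
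states that the fibrewise infimum of an invariant plurisubharmonic function is
plurisubharmonic.  The set
\[
 \Bigl\{(z,w)\in D\times\C^S:\ \im w_v>0,\ \ z-\sum_vw_vv\in D\Bigr\}
\]
is pseudoconvex and invariant, with convex fibres.  Apply the principle to the function
$\Phi_F(z-\sum w_vv)-4\pi t\sum\im w_v$.
\end{proof}

\subsection{The potential at the boundary}

\begin{proposition}\label{prop:nef}
The class $L-t\Delta'$ is nef on $X'$.
\end{proposition}

\begin{proof}
A class on a compact K\"ahler manifold is nef if it contains a closed positive current
all of whose Lelong numbers vanish \cite[Section~6]{Dem}.  We show that
$\omega+dd^c\psi$ extends to such a current.  In the interior its potentials are
locally bounded.

Let $P$ be a boundary point, in the stratum of a cone
$\sigma=\langle\rho_1,\dots,\rho_l\rangle$ whose interior lies in $C(F)$.  The interior
points near $P$ have the form
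\[
 z=z'+iy,\qquad y=\sum_jy_j\rho_j\in\sigma,
\]
with $z'$ in a fixed compact subset of $D$.  We can arrange that the equations $q_j$ of
the boundary divisors satisfy $\log|q_j|^2=-4\pi y_j+\text{const}$.  Since $f$ is
linear on $\sigma$, the local weight induced on $L-t\Delta'$ is, up to a constant,
\[
 \chi=\Phi_F+\psi+4\pi t f(y).
\]
It is plurisubharmonic away from the boundary.

Let $S$ be the set of vertices spanning the smallest perfect cone which contains
$\sigma$.  Then $y=x_\lambda$ for some $\lambda\in\R_{\ge0}^S$ with $|\lambda|=f(y)$.
Using this $\lambda$ in \eqref{eq:cut}, together with $\psi\le\psi_S$, gives
$\chi(z)\le\Phi_F(z')$.  Thus $\chi$ is bounded above and extends plurisubharmonically
across the boundary.

The Lelong number at $P$ is the lower limit of $\chi(z)/\log\operatorname{dist}(z,P)^2$
as $z\to P$.  It is therefore enough to bound $\chi$ from below along one sequence.  Put
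$\rho=\sum_j\rho_j\in\cS\cap C(F)$, and choose $z_0$ so that the images of
$z_n=z_0+in\rho$ converge to $P$.  Their distances from $P$ are comparable to
$e^{-2\pi n}$.

By \eqref{eq:moment}, $\rho\in S(z_n)$ for large $n$.  Every $w\in S(z_n)$ then lies in a
common cone with $\rho$, so $w\in S(z_{n+1})$ by \eqref{eq:monotone}.  The union of these
increasing sets is pairwise orthogonal.  By Lemma~\ref{lem:shimizu} it lies in a single
cone $\oC(F')$.  Section~\ref{subsec:perfect} provides a linear form $A$ on $U(F')$ with
$A(\rho)=f(\rho)$ and $A\ge1$ on $\cS\cap\oC(F')$.  It is nonnegative on $\oC(F')$.
Hence $Y_{F'}(z_n)-x_\lambda\in C(F')$ implies
\[
 |\lambda|\le A(x_\lambda)\le A\bigl(Y_{F'}(z_0)\bigr)+nf(\rho).
\]
Now \eqref{eq:lower}, used with $F'$, gives
\[
 \chi(z_n)\ge\Phi_F(z_n)-O(1)\ge-O(\log n).
\]
The Lelong number at $P$ is zero.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem~\ref{thm:slope} and of
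Theorem~\ref{thm:main}(1)]
Nefness descends along the surjection $X'\to\oX$.  Letting $t$ tend to $\sqrt d/(4\pi)$
shows that $(4\pi/\sqrt d)L-\Delta$ is nef.  For $a>4\pi/\sqrt d$, the class $aL-\Delta$
is a proper convex combination of this class and an ample class from
Proposition~\ref{prop:canonical}.  It is therefore ample.  In the cases of
Theorem~\ref{thm:main}(1) we may take $a=h$.
\end{proof}

\section{The mean number of cusps in type \texorpdfstring{$E_6$}{E6}}\label{sec:mass}

In this section $D$ has dimension $16$, and $t=1/12$.  There are two kinds of cusps.
For a cusp of rank $1$, the component $F$ is a ball of dimension $5$, $U(F)$ is a line,
and $m=10$.  For a cusp of rank $2$, the component is a point, $C(F)$ is a Lorentz cone of
dimension $8$, and $m=8$.  For $i=1,2$ and $s>0$ put
\[
 N_{i,s}(z)=\#\{\text{cusps $F$ of rank $i$}:
 \mu_v(z)<s\text{ for some }v\in\cS\cap C(F)\}.
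\]
Let $\nu$ be the measure $\omega^{16}/16!$, and let $\av$ denote the mean with respect to
$\nu$ over $\Gamma'\backslash D$.

\subsection{Fourier--Jacobi obstructions as volumes}

\begin{proposition}\label{prop:obstruction}
One has
\[
 \vol(L-t\Delta)\ge\bigl(1-\av N_{1,t}-\av N_{2,t}\bigr)L^{16}.
\]
Moreover, $\av N_{2,s}$ is a constant multiple of $s^{16}$.
\end{proposition}

\begin{proof}
Both sides of the inequality are multiplied by the degree on passing to $X'$, so we work
there.  Let $k$ be sufficiently divisible.  The cusp forms of weight $k$ for $\Gamma'$ form
a space of dimension $\nu(\Gamma'\backslash D)k^{16}+o(k^{16})$, and
$L^{16}=16!\,\nu(\Gamma'\backslash D)$ \cite{Mum1}.  At a cusp $F$ such a form has an
expansion
\[
 g=\sum_Tg_T(\xi,b)\,e^{2\pi iT(u)}\,\varpi_F^k.
\]
Here $T$ lies in the open dual cone $C(F)^\vee$ and is integral on the translation lattice
of $\Gamma'$.  Put
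\[
 R_F=\{T\in C(F)^\vee:T(v)<t\text{ for some }v\in\cS\cap C(F)\}.
\]

Suppose that $g_T=0$ for all $F$ and all $T\in kR_F$.  Then every index $T$ occurring at $F$
satisfies $T(v)\ge kt$ for all $v\in\cS\cap\oC(F)$.  For $v$ on the boundary of the cone, this
follows by regrouping the expansion into the one at the rank-one cusp of $v$.  Write a ray
generator $\rho$ as a nonnegative combination of the vertices of its perfect cone.  We obtain
$T(\rho)\ge ktf(\rho)$.  Thus $g$ is a section of $k(L-t\Delta')$.

For fixed $b$, the coefficient $g_T$ is a theta function on an abelian variety of dimension
$m$.  These theta functions form a space of dimension $\Pf(T)$, the Pfaffian of $T$ applied to
the commutator pairing on the period lattice.  It is homogeneous of degree $m$.  Let
$B_F=\Gamma'_F\backslash F$ and $n_F=\dim F$.  Integrating $\omega^{16}$ first over the real
translations and then over the abelian fibres gives
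\begin{equation}\label{eq:DH}
 \nu\Bigl(\Gamma'_F\backslash\Bigl\{z:\frac{Y_F(z)^{-1}}{4\pi}\in R_F\Bigr\}\Bigr)
 =\frac{L^{n_F}\cdot B_F}{n_F!}\int_{\Gamma'_F\backslash R_F}\Pf(T)\,dT,
\end{equation}
where the lattice of indices has covolume $1$.  This is the Duistermaat--Heckman formula for
the moment map \eqref{eq:moment}.  By unfolding, the sum of these volumes over the
$\Gamma'$-classes of cusps of rank $i$ is $\nu(\Gamma'\backslash D)\av N_{i,t}$.  The same
holds with any $s$ in place of $t$, and homogeneity gives the last assertion of the
proposition.  It remains to show that the number of linear conditions imposed at $F$ is at most
$k^{16}$ times \eqref{eq:DH}, up to $o(k^{16})$.

Let $F$ have rank $2$.  It suffices to impose the conditions for $T$ in a fundamental domain of
$\Gamma'_F$, which we take to be a finite union of rational polyhedral cones.  The function
$T\mapsto\inf\{T(v):v\in\cS\cap C(F)\}$ is concave and homogeneous, and it is positive on the
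rational rays spanning these cones.  Thus $R_F$ meets each cone in a bounded set with convex
complement.  The sum of $\Pf(T)$ over the relevant indices is therefore $k^{16}$ times a
convergent Riemann sum for \eqref{eq:DH}.

Let $F$ have rank $1$.  Then $g_T$ is a section of $\Theta_T\otimes L^k$ on $B_F$, where
$\Theta_T$ is the bundle of theta functions, of rank $\Pf(T)$.  With its $L^2$ metric this bundle
has seminegative curvature.  Indeed, the classical theta series with characteristics form a local
holomorphic orthogonal frame.  Their squared norms are constant multiples of
$(\det\im\tau(b))^{-1/2}$, where $\tau(b)$ is the period matrix \cite[Chapter~II]{Igu}.  Hence,
for $l<0$, the bundle $\Theta_T\otimes L^l$ has no nonzero section on any compact connected
submanifold of positive dimension.

Choose $a$ so that $aL$ is very ample on the Baily--Borel compactification of $B_F$.  Its boundary
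is finite.  Successive general hyperplane sections are therefore compact submanifolds
$B_4\supset\dots\supset B_0$ of $B_F$, and $B_0$ consists of $a^5(L^5\cdot B_F)$ points.  Filter
the sections by their successive orders of vanishing $j_1,\dots,j_5$ along this flag.  By the
preceding paragraph, only orders with $a\sum j_i\le k$ occur.  Consequently
\[
 h^0(B_F,\Theta_T\otimes L^k)\le\Pf(T)\Bigl(\frac{L^5\cdot B_F}{5!}\,k^5+O(k^4)\Bigr),
\]
with an error constant independent of $T$.  Summing over the indices $T\in kR_F$ gives the
required bound.
\end{proof}

\subsection{Cusps of rank two}

The next estimate is modelled on Rankin's bound for spherical caps \cite{Ran}.

\begin{lemma}[the packing bound]\label{lem:packing}
One has $\av N_{2,t}<1/4$.
\end{lemma}

\begin{proof}
Define $s$ by $8\pi^2s^2=3/4$.  Suppose that $N\ge1$ distinct cusps of rank $2$ have vectors
$v_j\in\cS\cap C(F_j)$ with $\mu_{v_j}(z)<s$.  Their cones are maximal, so no two of the $v_j$ lie
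in a common closed cone.  Lemma~\ref{lem:shimizu} gives $(v_i,v_j)\ge1$ for $i\ne j$.  For
$v=\sum v_j$, Lemma~\ref{lem:norm} then gives
\[
 N(N-1)\le(v,v)\le8\pi^2\mu_v(z)^2<\tfrac34N^2.
\]
Hence $N_{2,s}\le3$ everywhere.  By homogeneity,
\[
 \av N_{2,t}\le3\Bigl(\frac ts\Bigr)^{16}=3\Bigl(\frac{2\pi^2}{27}\Bigr)^8<0.245.\qedhere
\]
\end{proof}

\subsection{Cusps of rank one}

We may assume that a cusp of rank $1$ exists.  Let $\widetilde\bG$ be the simply connected cover of
$\bG$, and let $\cO$ be its minimal nilpotent orbit, of dimension $22$.  The rank-one cones together
form a real orbit $\cO^+\subset\cO(\R)$.  The symplectic form
\[
 \Omega_v([x,v],[y,v])=(v,[x,y])
\]
is defined over $\Q$.  At every place we use the measure $|\Omega^{11}/11!|$.

The closure of $\Gamma$ in $\bG(\Q_p)$ is compact.  Choose a maximal compact subgroup
$K_p\subset\widetilde\bG(\Q_p)$ containing its inverse image, with $K_p=\widetilde\bG(\Z_p)$ for
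almost all $p$.  Put
\[
 \begin{aligned}
 \cO_p&=\{v\in\cO(\Q_p):\exp v\in K_p,\ \exp(v/p)\notin K_p\},\\
 \cO_\infty(z)&=\{v\in\cO^+:\mu_v(z)<t\}.
 \end{aligned}
\]

\begin{lemma}[the mean value bound]\label{lem:mean}
One has
\[
 \av N_{1,t}\le\frac{12\,(4\pi^2t)^{11}}{11!}\prod_p\vol(\cO_p).
\]
\end{lemma}

\begin{proof}
For a cusp $F$ of rank $1$, the ray $C(F)$ contains a unique rational vector lying in every
$\cO_p$.  All elements of $\cS\cap C(F)$ are integral multiples of it.  Hence $N_{1,t}(z)$ is at
most the number of rational points of $\cO$ in $\cO_\infty(z)\times\prod_p\cO_p$.

The stabilizer of such a point is the semidirect product of a simply connected group of type $A_5$
and a Heisenberg group.  By Kneser's theorem and the Hasse principle \cite[Chapter~6]{PR}, each
$\cO(\Q_p)$ is a single orbit, and so is $\cO(\Q)\cap\cO^+$.  The stabilizer and $\widetilde\bG$
both have Tamagawa number $1$ \cite{Kot}.  Unfolding, as in Weil's form of Siegel's mean value
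theorem \cite{Wei}, shows that the mean number of rational points in the translates of our adelic
set equals its volume.  By strong approximation, this mean over
$\widetilde\bG(\Q)\backslash\widetilde\bG(\mathbb A)$ equals the mean over $z$ in an arithmetic
quotient of $D$.  Such means do not change on passing to a subgroup of finite index.

It remains to compute the real volume.  The circle $\exp(\theta H_z)$, of period $2\pi$, acts freely
on $\cO^+$ with Hamiltonian $c=(v,H_z)$.  Each level set is an orbit of the stabilizer of $z$.  The
$\mathfrak{sl}_2$ calculation of Lemma~\ref{lem:norm} identifies the $\mathfrak k_z$-component of
$v$ with $c$ times a noncompact root.  Such a root restricts to a half-spin weight of
$\mathrm{Spin}(10)$.  The reduced space covers the corresponding coadjoint orbit, which is simply
connected.  It is therefore the spinor variety, of dimension $10$ and degree $12$, with $2\pi c$ times
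the hyperplane class.  Hence
\[
 \vol\cO_\infty(z)=\int_0^{2\pi t}2\pi\cdot\frac{12\,(2\pi c)^{10}}{10!}\,dc
 =\frac{12\,(4\pi^2t)^{11}}{11!}.\qedhere
\]
\end{proof}

\begin{lemma}[the local volumes]\label{lem:local}
For every prime $p$, one has $\vol(\cO_p)\le(1-p^{-3})^{-1}(1-p^{-4})^{-1}$.
\end{lemma}

\begin{proof}
We use the structure of parahoric subgroups in \cite{Tit}.  Choose an Iwahori subgroup $I\subset K_p$
and an apartment containing its alcove.  Let $\alpha$ run over the Weyl conjugates of the highest
relative root; there are at most $72$.  Each root space $\fg_\alpha$ is a line, and its stabilizer is
a parabolic subgroup with Heisenberg radical $N_\alpha$.  Let $x_\alpha$ and $y_\alpha$ generate the
lattices
\[
 \{x\in\fg_\alpha:\exp x\in K_p\},\qquad\{y\in\fg_{-\alpha}:\exp y\in I\}.
\]
The Iwasawa and Bruhat decompositions show that every line in $\cO(\Q_p)$ is $I$-conjugate to some
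$\fg_\alpha$.  By the Iwahori factorization, $\cO_p$ is therefore covered by the cells
\[
 Z_\alpha=\Z_p^\times\Ad(I\cap N_{-\alpha})x_\alpha.
\]

Let $W_\alpha$ be the image of $I\cap N_{-\alpha}$ in the $20$-dimensional abelianization of
$N_{-\alpha}$.  The equation $[w,w']=\langle w,w'\rangle y_\alpha$ defines an integral symplectic form
on this lattice.  At the point $cx_\alpha$, the form $\Omega$ is
$c\,(x_\alpha,y_\alpha)\langle\ ,\ \rangle$ in these $20$ directions.  The direction of $y_\alpha$ and
the direction $\partial/\partial c$ are orthogonal to them and pair to $\pm(x_\alpha,y_\alpha)$.
Consequently
\begin{equation}\label{eq:cell}
 \vol(Z_\alpha)=(1-p^{-1})\,|(x_\alpha,y_\alpha)|_p^{11}\,[W_\alpha^\vee:W_\alpha]^{-1/2}.
\end{equation}
In $\mathrm{SL}_2(\Q_p)$, the product $\exp x_\alpha\exp y_\alpha$ has trace $2-(x_\alpha,y_\alpha)$ and
lies in a compact subgroup.  Thus $(x_\alpha,y_\alpha)\in\Z_p$.

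Suppose first that $K_p$ is hyperspecial, with reduction $E_6^\epsilon$, where $\epsilon=\pm1$.  The
measure on $\cO_p$ is equidistributed over the $\F_p$-points of the variety of long root lines.  The open
Bruhat cell has $p^{21}$ points, and by \eqref{eq:cell} its inverse image has volume at most $1-p^{-1}$.
The orders of $E_6^\epsilon(\F_p)$ and $\mathrm{SL}_6^\epsilon(\F_p)$ now give
\[
 \vol(\cO_p)\le\frac{(1-p^{-8})(1-\epsilon p^{-9})(1-p^{-12})}{(1-\epsilon p^{-3})(1-p^{-4})},
\]
which suffices.

Now suppose that $K_p$ is not hyperspecial.  We show that $\vol(\cO_p)<1$.  The cells with
$(x_\alpha,y_\alpha)\in p\Z_p$ contribute at most $72p^{-11}<1/4$.  Call the other cells \emph{large}.
For a large cell, $\exp x_\alpha$ and $\exp y_\alpha$ topologically generate $\mathrm{SL}_2(\Z_p)$, which
is not a pro-$p$ group.  Hence both have nontrivial image in the reductive quotient $\overline G$ of $K_p$,
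and $\exp x_\alpha\notin I$.  Integrality of the pairing gives $\Z_px_{-\alpha}=\Z_py_\alpha$, so
$\exp x_{-\alpha}\in I$ and $Z_{-\alpha}$ is not large.

Let $n_\alpha$ be the number of absolute roots of $\overline G$ on which the cocharacter $\alpha^\vee$ takes
the value $1$.  For a large cell, the image of $I\cap N_{-\alpha}$ in $\overline G(\F_p)$ has order at most
$p^{1+n_\alpha}$.  Since $\exp y_\alpha$ survives there, commutators in this image determine
$\langle\ ,\ \rangle$ modulo $p$.  This form therefore has rank at most $n_\alpha$ modulo $p$, and
\eqref{eq:cell} gives
\[
 \vol(Z_\alpha)\le(1-p^{-1})\,p^{-(20-n_\alpha)/2}.
\]

If $\bG$ splits over an unramified extension of $\Q_p$, the diagram of $\overline G$ is a proper subdiagram
of the extended diagram of $E_6$, and is not of type $E_6$.  It has at most $20$ positive roots, and its
components have type $A_l$ with $l\le5$, $D_4$, or $D_5$.  Thus $n_\alpha\le12$, and the large cells
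contribute at most $20(1-p^{-1})p^{-4}\le5/8$.

Otherwise $\bG$ is quasi-split and residually split at $p$, with relative root system $F_4$.  The roots of
$\overline G$ form a subset of this system.  There are $24$ long roots $\alpha$, and $n_\alpha\le14$.  The
large cells contribute at most $12(1-p^{-1})p^{-3}\le3/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2) and of general type]
For $t=1/12$, Lemmas~\ref{lem:mean} and~\ref{lem:local} give
\[
 \av N_{1,t}\le\frac{12}{11!}\Bigl(\frac{\pi^2}3\Bigr)^{11}\zeta(3)\zeta(4)
 <0.147\cdot1.302<\frac15.
\]
Together with Lemma~\ref{lem:packing} and Proposition~\ref{prop:obstruction}, this yields
\[
 \vol(K_{\oX})=\vol(12L-\Delta)>\frac{11}{20}(12L)^{16}.
\]
Thus $K_{\oX}$ is big in both cases of the theorem.  By Proposition~\ref{prop:canonical}, pluricanonical
forms on $\oX$ extend to every resolution.  Hence $X$ is of general type.
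\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:base}]
A smooth projective variety dominated by a rationally connected variety is rationally connected, and has no
nonzero pluricanonical forms.  For the second assertion, pull back pluricanonical forms from $X$.
\end{proof}

\section{Baily's variety and the two Albert algebras}\label{sec:albert}

Let $\Gamma$ now be Baily's group, the stabilizer in $G$ of the Freudenthal lattice
$\Z\oplus J_I\oplus J_I^\vee\oplus\Z$.  At the standard point cusp, $\Lambda_F=J_I$ and $C(F)$ is the positive
cone of the Albert algebra.  Let $J$ be $J_I$ or $J_E$, with identity $E$.  There is an isomorphism of lattices
$J\cong J_I$ which preserves the cubic norm and the positive cone \cite[proof of Lemma~3.1]{Hoe}.  We may
therefore describe the same variety in the coordinates of $J$.

The translation by $E$ and the inversion $Z\mapsto-Z^{-1}$ of $J$ belong to $\Gamma$, since $J$ is self-dual.
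Hence $\tau\mapsto\tau E$ induces a morphism
\[
 \iota_J:\mathbf P^1=\overline{\mathrm{SL}_2(\Z)\backslash\mathbb H}\longrightarrow\oX.
\]

\begin{proposition}[slopes of the Albert curves]\label{prop:curves}
One has
\[
 \deg\iota_{J_I}^*(aL-\Delta)=\frac{a-12}4,\qquad
 \deg\iota_{J_E}^*(aL-\Delta)=\frac{a-6}4.
\]
\end{proposition}

\begin{proof}
Weight $1$ restricts to weight $3$, so $\deg\iota_J^*L=1/4$.  The curve meets the boundary only at its cusp,
with multiplicity $f(E)$.

On $J_I$ every nonzero positive semidefinite element has trace at least $1$.  Thus $f\le\Tr$ and $f(E)\le3$.
The function $f$ is superadditive, and $E$ is the sum of three integral idempotents, so $f(E)=3$.

A positive semidefinite integral element of trace $1$ has rank one, because its quadratic trace is an integer
in $[0,1/3]$.  The algebra $J_E$ has no such element, so $f\le\Tr/2$ and $f(E)\le3/2$.  On the other hand,
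$J_E$ has $819$ positive rank-one elements of trace $2$, and their sum is $546E$
\cite[Theorem~1.2 and Corollary~6.2]{Hoe}.  Hence $f(E)\ge819/546=3/2$.
\end{proof}

The first formula proves the last assertion of Theorem~\ref{thm:slope}.  The ample threshold of Baily's
variety thus lies between $12$ and $4\pi=12.566\ldots$; we have not determined its exact value.  The second
calculation also places the $819$-point configuration in the canonical model: it spans the cone of the perfect
fan which contains the identity of $J_E$ in its relative interior.

\end{document}
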